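\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\Ad}{\mathbb A}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Kf}{K_{\mathrm f}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\rr}{\mathbf r}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\ord}{ord}
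\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Arithmetic QUE in positive characteristic]{Arithmetic quantum unique ergodicity for $\SL_d$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove arithmetic quantum unique ergodicity in the depth aspect for $\SL_d$, and for division algebras of degree $d$, over every global function field and for every $d\ge3$. A limit of cuspidal Hecke eigenfunctions which is invariant under the diagonal group is shown to be the uniform probability measure. In particular, such a limit cannot scar on the almost homogeneous sets that come from subfields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
A normalized eigenfunction $\phi$ of the Laplacian on a compact manifold defines a probability measure $\abs{\phi}^2d\mathrm{vol}$. Rudnick and Sarnak \cite{RS} conjectured that in negative curvature these measures become uniform as the eigenvalue grows. The special case of Hecke eigenfunctions on congruence quotients is called \emph{arithmetic quantum unique ergodicity} (AQUE). Lindenstrauss \cite{Lin} proved it for compact surfaces, by classifying the invariant measures that satisfy the entropy bound of \cite{BL} and a recurrence condition. Soundararajan \cite{Sou} showed that no mass escapes into the cusps, which settled the non-compact case.

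Silberman and Venkatesh \cite{SV1,SV2} posed the problem in higher rank. There one studies limits of Hecke eigenfunctions on $\Gamma\backslash G$ that are invariant under a maximal split torus. Using the measure rigidity theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL}, they solved it for division algebras of prime degree over $\mathbb Q$. Shem-Tov \cite{ST} showed that the Hecke operators at one place suffice for this.

The problem also makes sense when $G$ is a group over a non-archimedean local field. The symmetric space is then replaced by a building, and the large eigenvalue by a large conductor. Nelson \cite{Nel} constructed microlocal lifts for the principal series of $\GL_2(\mathbb Q_p)$ and proved AQUE for its compact arithmetic quotients. Over function fields, Kaneko and Koyama \cite{KK} treated Eisenstein series in the level aspect.

In this paper we solve the higher rank problem in positive characteristic for $\SL_d$ and for division algebras. We know of no earlier case of it. The relevant measure classification is due to Einsiedler, Lindenstrauss and Mohammadi \cite{ELM}. As they point out, it has to allow measures attached to proper subfields, of which a function field has infinitely many. These measures need not be homogeneous, and they occur even when $d$ is prime.

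\subsection{Statement of results}
Let $F$ be a global function field of characteristic $p$, with adele ring $\Ad$. Fix a place $\infty$ and put $k=F_\infty$. Let $B$ be a central simple $F$-algebra of degree $d\ge3$, with an identification $B\otimes_Fk=\Mat_d(k)$. Let $\GG$ be the group of elements of reduced norm one, let $\Kf$ be a compact open subgroup of its adelic points away from $\infty$, and set
\[
G=\SL_d(k),\qquad \Gamma=\GG(F)\cap\Kf,\qquad X=\Gamma\backslash G .
\]
Write $dx$ for the invariant probability measure on $X$, and $A$ for the diagonal subgroup of $G$. For a unit vector $\phi\in L^2(X)$ let $\mu_\phi=\abs\phi^2dx$. Hecke operators are taken outside a fixed finite set of places $S$, as in Section~\ref{sec:hecke}.

Let $\chi=(\chi_1,\dots,\chi_d)$ be a tuple of characters of $k^\times$. Let $I(\chi)$ be the principal series of $\GL_d(k)$ induced from the upper triangular group $P_0$. Let $c_{ij}$ be the conductor exponent of $\chi_i/\chi_j$, and put $c(\chi)=\min_{i\ne j}c_{ij}$. Let $N_\chi$ be the group of lower unipotent matrices $n$ with $\ord n_{ij}\ge c_{ij}/2$ for $i>j$. We denote by $f_\chi\in I(\chi)$ the function supported on $P_0N_\chi$ and equal to $1$ on $N_\chi$. This is the vector singled out by the principal series types of Howe and Roche \cite{How,Roc}. For $d=2$ it is the microlocal lift of \cite{Nel}.

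\begin{thm}\label{thm:que}
Let $B$ be a division algebra or $\Mat_d(F)$. Let $\pi_j$ be cuspidal automorphic representations of $(B\otimes\Ad)^\times$ with $\pi_{j,\infty}\simeq I(\chi^{(j)})$ and $c(\chi^{(j)})\to\infty$. In $\pi_j$ take a vector $f_{\chi^{(j)}}\otimes\xi_j$, where $\xi_j$ is fixed by $\Kf$ and spherical outside $S$. Suppose that its restriction $\phi_j$ to $X$ has norm one. Then $\mu_{\phi_j}$ converges weak-$*$ to $dx$.
\end{thm}

In particular the mass of $\phi_j$ equidistributes among the vertices of type $0$ in the quotient of the building by $\Gamma$. For division algebras, quotients of this kind are the source of the Ramanujan complexes of \cite{LSV}.

We will see that every limit of the measures in Theorem~\ref{thm:que} is $A$-invariant. The theorem is then a consequence of the next two results, which make no assumption on the representation at $\infty$.

\begin{thm}\label{thm:main}
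Let $B$ be any central simple algebra as above, and let $\phi_j\in L^2(X)$. Suppose:
\begin{enumerate}
\item each $\phi_j$ is a Hecke eigenfunction of norm one;
\item the measures $\mu_{\phi_j}$ have an $A$-invariant weak-$*$ limit $\mu$.
\end{enumerate}
Then $\mu$ is a multiple of $dx$.
\end{thm}

When $B$ is a division algebra, $X$ is compact and so $\mu=dx$. When $B$ is split, let $h\colon X\to\mathbb Q$ be the proper function defined in \eqref{eq:height}, which measures the instability of a vector bundle.

\begin{thm}\label{thm:escape}
Let $B=\Mat_d(F)$. There are $C,c>0$ with the following property. Let $\phi\in L^2(X)$ have norm one and be the restriction of a smooth vector, spherical outside $S$, in a cuspidal automorphic representation of $\GL_d(\Ad)$. Then $\mu_\phi(\{h\ge t\})\le Ce^{-ct}$ for all $t\ge0$.
\end{thm}

\begin{rem}
There is no condition on $p$ or on the size of the constant field. The degree $d$ may be composite, and it may be divisible by $p$.
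\end{rem}

\subsection{Discussion}

\subsubsection{Proof ideas}
The example to keep in mind is $F=\mathbb F_p(t)$ and $\Gamma=\SL_d(\mathbb F_p[t])$. Take a polynomial $u(t)$ of degree at least two, and let $k'\subset k$ be the closure of $F'=\mathbb F_p(u)$. The image in $X$ of
\[
Z=\SL_d(k')\,A
\]
carries an $A$-invariant probability measure of positive entropy. We must show that this measure does not occur in $\mu$.

The set $Z$ is Zariski dense in $G$ and is not a coset of a subgroup, so many of its Hecke translates may meet it. Shem-Tov and Silberman \cite{SS1,SS2} handle such products of subgroups by separating \emph{parallel} translates, which are counted, from \emph{transverse} ones, whose intersections have no mass. We use a measure-theoretic form of their dichotomy. If $\gamma Z\cap Z$ has positive measure in $Z$, then $\gamma$ carries a $k'$-rational projective frame to another one. This forces $\gamma$ to be defined over $F'$, up to a scalar.

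It remains to find Hecke operators with large eigenvalues whose supports avoid such $\gamma$. If $F/F'$ is separable, we use just one place of $F$ above each split place of $F'$. If it is inseparable, no place splits, but the elementary divisors of $\gamma$ have exponents that are congruent modulo $p$. In Lemma~\ref{lem:amp} we build an amplifier from double cosets whose exponents are distinct and not all congruent modulo $p$. The same amplifier excludes the measures that come from subalgebras when $d$ is composite.

\subsubsection{Strengthening the result}
The hypothesis $d\ge3$ is required by \cite{ELM}, and the use of measure rigidity means that we get no rate of convergence. We have not ruled out escape of mass for the algebras that are neither split nor division algebras. Our argument in the cusp needs tempered Hecke eigenvalues, which cusp forms on those groups need not have.

\subsection{Plan of the paper}
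Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:noncon} contains the amplifier and a criterion for non concentration. In Section~\ref{sec:entropy} we verify the hypothesis of the following theorem. It applies to all lattices of inner type, and hence to $\Gamma$.

\begin{thm}[{\cite[Thm.~1.1]{ELM}}]\label{thm:elm}
Let $\nu$ be an $A$-invariant and ergodic probability measure on $X$, with positive entropy for some $a\in A$. Then there is a closed subgroup $\Sigma<G$, with $A/(A\cap\Sigma)$ compact, and a $\Sigma$-invariant probability measure $\nu_0$ on a closed $\Sigma$-orbit, such that
\[
\nu=\int_{A/(A\cap\Sigma)}a_*\nu_0\,da .
\]
\end{thm}

In Section~\ref{sec:structure} we determine the groups $\Sigma$ and their rational structure. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, Theorem~\ref{thm:escape} in Section~\ref{sec:escape}, and Theorem~\ref{thm:que} in Section~\ref{sec:lift}.

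\section{Conventions and notation}\label{sec:notation}

\subsection{Fields and groups}
Let $q_0$ be the size of the constant field of $F$. A place $v$ has ring of integers $\cO_v$, uniformizer $\varpi_v$, and residue field of size $q_v=q_0^{\deg v}$. At $\infty$ we drop the subscript. For large $m$ there are $\asymp q_0^m/m$ places of degree $m$.

Let $K_n$ be the kernel of reduction modulo $\varpi^n$ in $\SL_d(\cO)$, and let $u_{ij}(x)=1+xe_{ij}$. A measure on $X$ and its $\Gamma$-invariant lift to $G$ are denoted by the same letter. A \emph{box} is a set $xK_n\subset G$ with $xK_nx^{-1}\cap\Gamma=\{1\}$. Boxes inject into $X$, and they cover $G$. Implied constants may depend on $F,\infty,B,\Kf$ and $S$, but never on the eigenfunction.

\subsection{Hecke operators}\label{sec:hecke}
By strong approximation \cite{Pra}, $X=\GG(F)\backslash\GG(\Ad)/\Kf$. Fix an $F$-basis of $B$. Let $S\ni\infty$ be any finite set of places such that, for $v\notin S$, the $\cO_v$-span of the basis is a ring isomorphic to $\Mat_d(\cO_v)$, and such that $\prod_{v\notin S}\SL_d(\cO_v)$ is a direct factor of $\Kf$.

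A compactly supported bi-$\Kf$-invariant function $\tau$ acts on $L^2(X)$ by
\[
\tau\phi(g)=\sum_{\gamma\in\Gamma\backslash\GG(F)}\tau(\gamma^{-1})\phi(\gamma g).
\]
The spherical Hecke algebras at the places $v\notin S$ generate a commutative algebra which is closed under adjoints. A \emph{Hecke eigenfunction} is a joint eigenfunction of this algebra.

Let $\Lambda^+$ be the set of $\lambda\in\Z^d$ with $\lambda_1\ge\dots\ge\lambda_d$ and $\sum\lambda_i=0$. Put $\rho(\lambda)=\frac12\sum_{i<j}(\lambda_i-\lambda_j)$. An element has \emph{type $\lambda$ at $v$} if it lies in the $\SL_d(\cO_v)$-double coset of $\diag(\varpi_v^{\lambda_i})$. This double coset contains $\asymp q_v^{2\rho(\lambda)}$ cosets. Its characteristic function $T_{v,\lambda}$ has Satake transform
\begin{equation}\label{eq:satake}
q_v^{\rho(\lambda)}P_\lambda(z;q_v^{-1}),\qquad z\in(\C^\times)^d,
\end{equation}
where $P_\lambda$ is the Hall--Littlewood Laurent polynomial \cite{Mac}. The specialization $P_\lambda(z;0)$ is the Schur function $s_\lambda(z)$. If $\gamma\in\GG(F)$ has type $\lambda(v)$ at each $v\notin S$, we give it the weight
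\[
W(\gamma)=\prod_{v\notin S}q_v^{-\rho(\lambda(v))}.
\]

\section{Non concentration on sets with small stabilizers}\label{sec:noncon}

\subsection{The amplifier}
Call $\lambda\in\Lambda^+$ \emph{admissible} if its entries are distinct and are not all congruent modulo $p$. The following lemma refines \cite[Lem.~A.1]{SV2} by restricting the double cosets that may be used.

\begin{lem}\label{lem:amp}
There are a finite set $\cM$ of admissible elements and a constant $c>0$ such that, whenever $q_v$ is large enough, every character of the Hecke algebra at $v$ has absolute value at least $c\,q_v^{\rho(\lambda)}$ on $T_{v,\lambda}$ for some $\lambda\in\cM$.
\end{lem}

\begin{proof}
Order the Satake parameters so that $y_i=z_{i+1}/z_i$ satisfies $\abs{y_i}\le1$ for all $i$. For $\lambda\in\Lambda^+$ we then have $\abs{z^\lambda}\ge1$, and $P_\lambda(z;t)=z^\lambda R_\lambda(y;t)$ with $R_\lambda$ a polynomial in $y$ and $t$. By \eqref{eq:satake} and compactness, it suffices to find, for each $y$ in the closed unit polydisc, an admissible $\lambda$ with $R_\lambda(y;0)\ne0$.

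Let $I=\{i:y_i\ne0\}$, and let $L<\GL_d(\C)$ be the Levi subgroup with simple roots indexed by $I$. Choose $z\in(\C^\times)^d$ with $z_{i+1}/z_i=y_i$ for $i\in I$. Only the weights that differ from $\lambda$ by a sum of roots of $L$ contribute to $R_\lambda(y;0)$. Hence $R_\lambda(y;0)=z^{-\lambda}s^L_\lambda(z)$, where $s^L_\lambda$ is the character of $L$ with highest weight $\lambda$.

Weyl's formula defines the Laurent polynomial $s^L_\lambda$ for all $\lambda\in\Z^d$. Put $\lambda^0=e_{i+1}-e_i$, where $i\in I$ if $I\neq\emptyset$ and $i=1$ otherwise. Then $s^L_{\lambda^0}$ is $-1$ in the first case and a monomial in the second, so it does not vanish at $z$. Fix $\eta\in\Lambda^+$ with distinct entries. By Weyl's formula, the sequence $s^L_{\lambda^0+np\eta}(z)$ satisfies a linear recurrence in $n$ whose characteristic roots are non-zero. Since it is non-zero at $n=0$, it is non-zero for arbitrarily large $n$. For large $n$ the vector $\lambda^0+np\eta$ lies in $\Lambda^+$ and has distinct entries. As $d\ge3$, both $0$ and $1$ occur among its entries modulo $p$.
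\end{proof}

We enlarge $\cM$ so that it is stable under $\lambda\mapsto(-\lambda_d,\dots,-\lambda_1)$, and we enlarge $S$ so that the lemma holds for all $v\notin S$. Given a Hecke eigenfunction $\phi$, choose $\lambda$ as in the lemma, and let $\tau_v$ be the multiple of $T_{v,\lambda}$ with $\tau_v\phi=\phi$.

For $v\ne w$, let $\cG_{v,w}$ be the set of $\gamma\in\GG(F)$ that have types in $\cM$ at $v$ and $w$ and lie in $\Kf$ at the other finite places. Define $\cG_{v,v}$ in the same way, allowing at $v$ all types whose entries are at most $2\max_{\lambda\in\cM}\lambda_1$ in absolute value. In both cases the function $\gamma\mapsto(\tau_v^*\tau_w)(\gamma^{-1})$ is supported on $\cG_{v,w}$, and
\begin{equation}\label{eq:coeff}
(\tau_v^*\tau_w)(\gamma^{-1})\ll W(\gamma).
\end{equation}
For $v\ne w$ this is immediate. For $v=w$, note that by \eqref{eq:satake} the Satake transform of $\tau_v$ is $O(1)$ on the torus $\abs{z_i}=1$. By the Plancherel formula $\tau_v^*\tau_v$ has $L^2$-norm $O(1)$, which gives \eqref{eq:coeff}.

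\begin{lem}\label{lem:basic}
Let $\phi$ be a Hecke eigenfunction of norm one, let $V$ be a Borel subset of a box, and let $\cP$ be a finite set of places outside $S$. Then
\begin{equation}\label{eq:basic}
\abs\cP^2\mu_\phi(V)^{3/2}\ll\sum_{v,w\in\cP}\ \sum_{\gamma\in\cG_{v,w}}W(\gamma)\,\mu_\phi(V\cap\gamma V)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Put $\tau=\sum_{v\in\cP}\tau_v$ and $\phi_V=\phi1_{\Gamma V}$. Since $\tau$ is normal, $\tau^*\phi=\abs\cP\phi$. Hence
\[
\abs\cP\mu_\phi(V)=\langle\tau\phi_V,\phi\rangle\le\norm{\tau\phi_V}.
\]
Unfolding gives
\[
\norm{\tau\phi_V}^2=\sum_{v,w\in\cP}\ \sum_{\gamma\in\GG(F)}(\tau_v^*\tau_w)(\gamma^{-1})\int_{V\cap\gamma^{-1}V}\phi(\gamma g)\overline{\phi(g)}\,dg .
\]
The integral is at most $\mu_\phi(V\cap\gamma V)^{1/2}\mu_\phi(V)^{1/2}$ in absolute value. Now apply \eqref{eq:coeff}.
\end{proof}

\subsection{A criterion for non concentration}
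For a subgroup $H<\GG(F)$, let $n_H(v,w)$ be the sum of $W(\gamma)$ over the distinct cosets $\gamma\Kf$ with $\gamma\in H\cap\cG_{v,w}$. The next definition is a variant, suited to our amplifier, of Marshall's notion of a weakly small subgroup \cite{Mar}.

\begin{defn}\label{def:small}
The group $H$ is \emph{small} if there is an infinite set $\cQ$ of places outside $S$ such that, for distinct $v,w\in\cQ$,
\[
n_H(v,v)\ll_H1\qquad\text{and}\qquad n_H(v,w)\ll_H(q_vq_w)^{-1/2}.
\]
\end{defn}

\begin{prop}[cf.\ {\cite[\S3]{SS2}}]\label{prop:criterion}
Let $\mu$ be a weak-$*$ limit of the measures $\mu_{\phi_j}$ of Hecke eigenfunctions. Let $Z\subset G$ be a Borel set and $H$ a small subgroup. If $\mu(Z\cap\gamma Z)=0$ for every $\gamma\in\GG(F)\setminus H$, then $\mu(Z)=0$.
\end{prop}

\begin{proof}
It suffices to show that $\mu(C)=0$ for each compact $C\subset Z$ contained in a box $xK_r$. Apply \eqref{eq:basic} to $V=CK_n$ with $n\ge r$. Only the finitely many $\gamma\in\cG_{v,w}\cap xK_rx^{-1}$ contribute, and their cosets $\gamma\Kf$ are distinct. All the sets involved are compact and open, so we may let $j\to\infty$. We then let $n\to\infty$, so that $V\cap\gamma V$ decreases to $C\cap\gamma C$. The terms with $\gamma\notin H$ disappear, leaving
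\[
\abs\cP^2\mu(C)^{3/2}\ll\mu(C)^{1/2}\sum_{v,w\in\cP}n_H(v,w).
\]
For $\cP\subset\cQ$ this gives $\mu(C)\ll_H\abs\cP^{-1}+\max_{v\in\cP}q_v^{-1}$, which can be made arbitrarily small.
\end{proof}

\section{Positive entropy}\label{sec:entropy}

As in \cite{BL,SV2}, we bound the mass of tubes around pieces of $A$-orbits. In our setting a tube is a coset of a compact group, which makes the returns easy to count.

\begin{prop}\label{prop:tube}
There is $c>0$ with the following property. Let $\Omega\subset G$ be compact, and let $r$ be such that $xK_r$ is a box for all $x\in\Omega$. For $n\ge r$ put $J_n=(A\cap K_r)K_n$. Then
\[
\mu_\phi(xJ_n)\ll_{\Omega,r}e^{-cn}
\]
for all $x\in\Omega$ and all Hecke eigenfunctions $\phi$ of norm one.
\end{prop}

\begin{proof}
We may assume that $n$ is large. Let $\cP$ be the set of places of degree $m=\lfloor\kappa n\rfloor$, with $\kappa>0$ to be chosen. For $v,w\in\cP$ put $R=\cG_{v,w}\cap xJ_nx^{-1}$. We claim that $\abs R\ll1$.

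Let $\gamma,\gamma'\in R$. Since $J_n$ is diagonal modulo $\varpi^n$, the matrix $\gamma\gamma'-\gamma'\gamma$ has norm $\ll_\Omega q^{-n}$ at $\infty$. If $\gamma^{-1}\gamma'-1$ is nilpotent, then its conjugate by $x$ is diagonal modulo $\varpi^n$ and has $d$th power zero, so it has norm $\ll_\Omega q^{-n/d}$. The coordinates of these two elements of $B$ have poles of total degree $O(m)$ away from $\infty$. If $\kappa$ is small enough, independently of $\Omega$ and $r$, the product formula forces them to vanish. Thus $R$ generates a commutative $F$-algebra $E$, and $R$ injects into the quotient of $E$ by its nilradical.

That quotient is a product of at most $d^2$ fields $E_i$, each of degree at most $d^2$ over $F$. The image of $\gamma\in R$ in $E_i$ is an eigenvalue of $\gamma$. At every place other than $v$ and $w$, including $\infty$, the element $\gamma$ lies in a compact group. So its image is a unit at all places of $E_i$ not above $v$ or $w$. At the remaining places its valuation is $O(1)$. This leaves $O(1)$ possibilities for its divisor. Since $E_i$ has at most $q_0^{d^2}$ constants, the claim follows.

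We have $W(\gamma)\le1$ always, and $W(\gamma)\le q_0^{-2m}$ on $\cG_{v,w}$ for $v\ne w$. Lemma~\ref{lem:basic} now gives $\mu_\phi(xJ_n)\ll\abs\cP^{-1}+q_0^{-2m}\ll mq_0^{-m}$.
\end{proof}

Fix $a\in A$ whose entries have distinct valuations. The passage from tubes to entropy is standard. We include it because $X$ may be non-compact.

\begin{prop}\label{prop:entropy}
Let $\mu$ be as in Theorem~\ref{thm:main}. Then almost every $A$-ergodic component of $\mu$ has positive entropy for $a$.
\end{prop}

\begin{proof}
Otherwise the components of entropy zero combine to give an $a$-invariant probability measure $\mu_0$ of entropy zero, bounded by a multiple of $\mu$. The bound of Proposition~\ref{prop:tube} holds for $\mu$, and hence for $\mu_0$.

There is a constant $D$ with $[K_r:K_r\cap a^{\pm1}K_ra^{\mp1}]\le D$ for all $r\ge1$. Let $0<\epsilon\le1/4$, and choose a compact $K_1$-invariant set $\Omega\subset X$ with $\mu_0(\Omega)\ge1-\epsilon$. Take $r$ so large that $K_r$ and $a^{\pm1}K_ra^{\mp1}$ lie in a subgroup of $K_1$ acting freely on $\Omega$. Partition $X$ into $X\setminus\Omega$ and the finitely many $K_r$-orbits in $\Omega$.

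Let $Y\subset\Omega$ be an atom of the refinement of this partition over the times $-n,\dots,n$. Let $b$ be the number of these times $i$ with $Ya^i\not\subset\Omega$. We claim that $Y$ is covered by at most $D^b$ orbits of $J_n$. For an interval $I\ni0$ put $K_I=\bigcap_{i\in I}a^iK_ra^{-i}$. The atom lies in one orbit of $K_{\{0\}}$. When we extend $I$ by an adjacent time $i$, each orbit $xK_I$ with $x\in Y$ splits into at most $D$ orbits. If $Ya^i\subset\Omega$, only one of these meets $Y$. Indeed, if $xg\in Y$ with $g\in K_I$, then $xa^i(a^{-i}ga^i)\in xa^iK_r$, and freeness gives $a^{-i}ga^i\in K_r$. Since $K_{[-n,n]}\subset J_n$ for $n\geq r$, the claim follows.

By Markov's inequality, the atoms $Y\subset\Omega$ with $b\le4\epsilon(2n+1)$ have total mass at least $1/2$. Each has mass $\ll_{\Omega,r,\mu_0}D^{4\epsilon(2n+1)}e^{-cn}$. For small $\epsilon$ this decays exponentially in $n$, so $\mu_0$ has positive entropy. This is a contradiction.
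\end{proof}

\section{Almost homogeneous measures}\label{sec:structure}

A partition of $\{1,\dots,d\}$ defines a block diagonal subalgebra $\mathfrak m\subset\Mat_d(k)$. We call $M=\mathfrak m\cap G$ a \emph{block subgroup}.

A \emph{subfield form} is a pair $(B',k')$ of the following kind. The field $k'\subsetneq k$ is closed, the field $F'=F\cap k'$ is infinite, and $B'\subset B$ is an $F'$-subalgebra with $B'\otimes_{F'}F=B$, whose $k'$-span is $g_1\Mat_d(k')g_1^{-1}$ for some $g_1\in\GL_d(k)$. Note that $F/F'$ is finite, and that $F'\ne F$ because $F$ is dense in $k$. Choose a diagonal matrix $t$ with $\det t=\det g_1$, and put
\[
Z(B',k')=g_1\SL_d(k')At^{-1}\subset G .
\]
We give this set the image of the Haar measure class of $\SL_d(k')\times A$, and call it the \emph{natural} class. By the Skolem--Noether theorem, $g_1$ is determined up to right multiplication by $k^\times\GL_d(k')$. Such a change affects neither the set nor the class.

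\begin{prop}\label{prop:structure}
Let $\nu$ be as in Theorem~\ref{thm:elm}. Then one of the following holds.
\begin{enumerate}
\item $\nu=dx$.
\item $\nu$ is carried by $\Gamma gM$, where $M$ is a block subgroup and $gMg^{-1}$ is the centralizer in $G$ of a separable field extension $F\subsetneq E\subset B$.
\item There is a subfield form $(B',k')$ such that $\nu(\Gamma Z)=1$ for every Borel set $Z\subset Z(B',k')$ that is conull for the natural class.
\end{enumerate}
\end{prop}

For the rest of the section let $\Sigma$ and $\nu_0$ be as in Theorem~\ref{thm:elm}, with $\nu_0$ supported on $\Gamma g\Sigma$. Put
\[
A_0=A\cap\Sigma,\qquad V_{ij}=\{x\in k:u_{ij}(x)\in\Sigma\}.
\]
Since $A/A_0$ is compact, the valuation vectors of elements of $A_0$ have finite index among those of $A$. The first lemma is a local product decomposition of the kind familiar from the theory of contraction groups \cite{BW}.

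\begin{lem}\label{lem:open}
The group generated by $A_0$ and the $u_{ij}(V_{ij})$ is open in $\Sigma$.
\end{lem}

\begin{proof}
Let $a\in A_0$. Let $N$ be the unipotent group expanded by $x\mapsto axa^{-1}$, and let $P$ be the opposite parabolic subgroup. An element near $1$ factors uniquely as $x=bu$, with $b\in P$ and $u\in N$ near $1$. We claim that $b,u\in\Sigma$ if $x\in\Sigma$ is close enough to $1$.

Suppose that $x_l=b_lu_l\to1$ in $\Sigma$ with $u_l\notin\Sigma$. Put $\Sigma_N=\Sigma\cap N$ and $C=K_1\cap N$. We may assume that $u_l\in C$. The groups $a^{-n}Ca^n$ shrink to $\{1\}$ and $\Sigma_N$ is closed. So there is a least $n=n_l\ge1$ with $a^nu_la^{-n}\notin C\Sigma_N$. Write $a^nu_la^{-n}=c_l\sigma_l$, with $\sigma_l\in\Sigma_N$ and with $c_l$ in the compact set $aCa^{-1}\setminus C\Sigma_N$. Then $(a^{n_l}b_la^{-n_l})c_l\in\Sigma$. The first factor tends to $1$, because conjugation by $a$ does not increase the entries of elements of $P$. A limit point of $(c_l)$ therefore lies in $\Sigma_N$ but not in $C\Sigma_N$. This is absurd, and the claim follows.

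Apply the claim to an $a$ whose entries have distinct valuations, and then to $a^{-1}$. This writes every small element of $\Sigma$ as a product of small diagonal, lower unipotent and upper unipotent elements of $\Sigma$. If a small unipotent factor lies in the group attached to a closed set of at least two roots, choose $a\in A_0$ expanding some but not all of them. The claim splits the factor further. By induction we arrive at single root groups.
\end{proof}

The orbit of $\Gamma g$ under this open subgroup has positive $\nu_0$-measure. The $A$-average of the normalized restriction of $\nu_0$ to it is $A$-invariant and absolutely continuous with respect to $\nu$. By ergodicity it equals $\nu$. We may therefore assume that \emph{$\Sigma$ is generated by $A_0$ and the $u_{ij}(V_{ij})$}. The group $\Delta=g^{-1}\Gamma g\cap\Sigma$ is a lattice in $\Sigma$.

Write $i\sim j$ if $i=j$ or $V_{ij}\ne0$.

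\begin{lem}\label{lem:dense}
The relation $\sim$ is an equivalence relation. If $M$ is the corresponding block subgroup, then $\Sigma\subset M$ and $\Delta$ is Zariski dense in $M$.
\end{lem}

\begin{proof}
Taking commutators gives
\begin{equation}\label{eq:comm}
V_{ij}V_{jl}\subset V_{il}\qquad(i,j,l\text{ distinct}),
\end{equation}
so $\sim$ is transitive. Suppose that $i\sim j$ but $j\not\sim i$, and let $I=\{l:j\sim l\}$. Then $\Sigma$ lies in a parabolic subgroup $L\ltimes N$ whose blocks are $I$ and its complement. Moreover $\Sigma=(\Sigma\cap L)\ltimes(\Sigma\cap N)$, and $\Sigma\cap N\ne1$. Choose $a\in A_0$ which contracts $N$ and whose entries have constant valuation on each block. Conjugation by $a$ preserves $\Sigma\cap L\cap K_1$ and strictly shrinks $\Sigma\cap N\cap K_1$. So $\Sigma$ is not unimodular, although it contains a lattice. This proves symmetry, and clearly $\Sigma\subset M$.

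For density we follow Furstenberg \cite{Fur}. Let $\mathcal W$ be the space of polynomials of degree at most $n$ on $\Mat_d(k)$ that vanish on $\Delta$. It is stable under left translation by $\Delta$. The map $\sigma\mapsto\sigma\mathcal W$ pushes the invariant probability measure on $\Sigma/\Delta$ forward to a Grassmannian. Choose $a\in A_0$ on which the distinct weights of $A$ in the Pl\"ucker representation have distinct absolute values. Every $a$-recurrent point of the Grassmannian is then fixed by $A$. By Poincar\'e recurrence and continuity, $A$ fixes $\sigma\mathcal W$ for every $\sigma\in\Sigma$. The groups $\sigma^{-1}A\sigma$ generate $M$, so $\mathcal W$ is $M$-stable. Its elements vanish at $1$, and hence on $M$.
\end{proof}

\begin{lem}\label{lem:field}
If $M=G$, there are an infinite closed subfield $k'\subset k$ and a diagonal matrix $t\in\GL_d(k)$ such that $\Sigma=t\,\SL_d(k')\,t^{-1}A_0$ and $A_0\subset k^\times\GL_d(k')$.
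\end{lem}

\begin{proof}
The set $k_{ij}=\{x\in k:xV_{ij}\subset V_{ij}\}$ is a closed subring. It contains $a_i/a_j$ for all $a\in A_0$, so it contains $\mathbb F_p((\theta))$ for some $\theta$ with $0<\abs\theta<1$. As $k$ is finite over this field, $k_{ij}$ is a field.

Let $i,j,l$ be distinct, and let $x\in V_{ij}$ and $y\in V_{ji}$ be non-zero. By \eqref{eq:comm}, $xyV_{jl}\subset yV_{il}\subset V_{jl}$. Thus $xy$ lies in the field $k_{jl}$, and both inclusions are equalities. Hence $V_{il}=xV_{jl}$. In the same way $V_{lj}=V_{li}x$.

Since $d\ge3$, it follows that all the $V_{ij}$ are proportional, so all the $k_{ij}$ are the same field $k'$. Since $xV_{jl}$ does not depend on the non-zero element $x\in V_{ij}$, each $V_{ij}$ is a line $x_{ij}k'$. We have $x_{ij}x_{jl}\in x_{il}k'$ and $x_{ij}x_{ji}\in k'$. Thus $V_{ij}=(t_i/t_j)k'$, where $t_1=1$ and $t_i=x_{i1}$ for $i>1$. The lemma follows.
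\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
Suppose first that $M$ has $r\ge2$ blocks. Then $\nu$ is carried by $\Gamma gM$. By Lemma~\ref{lem:dense}, the $F$-span of $g\Delta g^{-1}$ is a subalgebra of $B$ whose $k$-span is $g\mathfrak mg^{-1}$. Its center $E$ satisfies $E\otimes k\simeq k^r$ and has centralizer $gMg^{-1}$ in $G$. To obtain (2) we must show that $E$ is a field.

If it is not, it contains an idempotent $e\ne0,1$. Choose a non-zero $b\in eB(1-e)$. The idempotent $e'=g^{-1}eg$ is central in $\mathfrak m$, so $y^{-1}by\in e'\Mat_d(k)(1-e')$ for all $y\in gM$. Hence there is $a\in A$ such that $(ya^n)^{-1}b(ya^n)\to0$ for all such $y$. The $\Gamma$-conjugates of $b$ have bounded denominators, so they stay away from $0$. Therefore $\Gamma ya^n$ leaves every compact set. This contradicts Poincar\'e recurrence for $\nu$.

Now suppose that $M=G$, and take $k'$ and $t$ from Lemma~\ref{lem:field}. If $k'=k$, then $\Sigma=G$ and (1) holds. Otherwise put
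\[
g_1=gt,\qquad F'=F\cap k',\qquad B'=B\cap g_1\Mat_d(k')g_1^{-1}.
\]
Every $\gamma\in g\Delta g^{-1}$ is a scalar multiple of an element of $g_1\GL_d(k')g_1^{-1}$. If $\tr\gamma\ne0$, it follows that $\gamma/\tr\gamma\in B'$. By Zariski density the elements of non-zero trace span $B$. So $B'$ contains an $F$-basis of $B$. This basis is also a $k'$-basis of $g_1\Mat_d(k')g_1^{-1}$, and hence an $F'$-basis of $B'$. Taking ratios of coordinates, we see that
\begin{equation}\label{eq:rational}
B\cap k^\times g_1\Mat_d(k')g_1^{-1}=F^\times B'.
\end{equation}
In particular $F'$ is infinite, because $\Delta$ is. Thus $(B',k')$ is a subfield form.

Finally, $\nu_0$ is invariant under $\Sigma^+=t\,\SL_d(k')\,t^{-1}$. So $\nu$ is the average of the translates of $\nu_0$ by $sa$, with respect to an absolutely continuous probability measure on the pairs $(s,a)\in\Sigma^+\times A$. Since $A_0$ normalizes $\Sigma^+$, for each $x\in g\Sigma$ the map $(s,a)\mapsto xsa$ carries the Haar class to the natural class on $Z(B',k')$. This gives (3).
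\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The stabilizers are small}

\begin{lem}\label{lem:levi}
Let $F\subsetneq E\subset B$ be a separable field extension. Then the centralizer $H$ of $E$ in $\GG(F)$ is small.
\end{lem}

\begin{proof}
Let $r=[E:F]$ and $m=d/r$. Let $\cQ$ consist of the places $v\notin S$ that split completely in $E$ and for which the maximal order of $E\otimes F_v$ lies in $\Mat_d(\cO_v)$. This set is infinite. Since $B$ is free over $E$, the primitive idempotents of $E\otimes F_v$ split $\cO_v^d$ into $r$ summands of rank $m$. So, after conjugation by $\GL_d(\cO_v)$, the group $H$ lies in $\GL_m(F_v)^r$.

The number of cosets of type $\lambda$ in that group is $\ll\max q_v^{e}$. Here the maximum is over the partitions of $\{1,\dots,d\}$ into $r$ blocks of size $m$, and $e$ is the sum of $\lambda_i-\lambda_j$ over the pairs $i<j$ in a common block. If the $b$th block contains $s_b$ of the indices $1,\dots,s$, then
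\[
e=\sum_{s=1}^{d-1}(\lambda_s-\lambda_{s+1})\sum_{b=1}^rs_b(m-s_b),
\qquad
\rho(\lambda)=\sum_{s=1}^{d-1}(\lambda_s-\lambda_{s+1})\frac{s(d-s)}2 .
\]
By Cauchy--Schwarz the inner sum is at most $s(d-s)/r\le s(d-s)/2$. For $s=1$ it equals $m-1\le\frac{d-1}2-\frac12$. Hence $e\le\rho(\lambda)-\frac12(\lambda_1-\lambda_2)$.

For $\gamma\in\cG_{v,w}$ the coset $\gamma\Kf$ is determined by its components at $v$ and $w$. Admissible types have $\lambda_1>\lambda_2$, so both bounds in Definition~\ref{def:small} follow.
\end{proof}

\begin{lem}\label{lem:subfield}
If $(B',k')$ is a subfield form, then $H=\GG(F)\cap F^\times B'$ is small.
\end{lem}

\begin{proof}
Fix an $F'$-basis $(b_l)$ of $B'$. Outside a finite set $S'\supset S$ it is an $\cO_v$-basis of $\Mat_d(\cO_v)$. Write $\gamma\in H$ as $c\gamma'$, with $c\in F^\times$ and $\gamma'\in B'$. In this basis, left multiplication by $\gamma'$ has a matrix with entries in $F'$. If $\gamma$ has type $\lambda$ at $v\notin S'$, the elementary divisors of this matrix at $v$ have the exponents
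\begin{equation}\label{eq:divisors}
\lambda_i-\ord_vc\qquad(1\le i\le d),
\end{equation}
each repeated $d$ times. These exponents are determined by the valuations of minors, and so by the restriction of $\ord_v$ to $F'$.

Suppose that $F/F'$ is separable. Infinitely many places of $F'$ split completely in $F$ and lie below no place of $S'$. Form $\cQ$ by choosing one place of $F$ above each of them. Every $v\in\cQ$ has the same restriction to $F'$ as some $v_1\notin\cQ\cup S'$. If $v,w\in\cQ$ and $\gamma\in H\cap\cG_{v,w}$, then $\gamma$ has type $0$ at $v_1$, and therefore at $v$. Thus $n_H(v,v)\le1$, and $n_H(v,w)=0$ for $v\ne w$.

Suppose that $F/F'$ is inseparable. Since $F$ is a function field in one variable over a finite field, this means that $F'\subset F^p$. Let $\cQ$ be the complement of $S'$. The exponents \eqref{eq:divisors} are divisible by $p$, so $\lambda$ is not admissible. Thus $n_H(v,w)=0$ for $v\ne w$.

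To bound $n_H(v,v)$, let $\cO_v^p$ be the ring of $p$th powers. The $\cO_v^p$-algebra $\bigoplus_l\cO_v^pb_l$ has the same reduction as $\Mat_d(\cO_v)$. Lifting matrix units shows that it is conjugate to $\Mat_d(\cO_v^p)$ under $\GL_d(\cO_v)$. So we may assume that $H\subset F_v^\times\GL_d(F_v^p)$. The field $F_v^p$ has residue field of size $q_v$ and uniformizer $\varpi_v^p$. The number of cosets of type $\lambda$ that meet $H$ is therefore $\ll q_v^{2\rho(\lambda)/p}\le q_v^{\rho(\lambda)}$. Hence $n_H(v,v)\ll1$.
\end{proof}

\subsection{Excluding the exceptional components}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\mu\ne0$. By Proposition~\ref{prop:entropy}, almost every $A$-ergodic component $\nu$ of $\mu$ is described by Proposition~\ref{prop:structure}. It suffices to find a countable family of $\mu$-null sets such that each $\nu$ of kind (2) or (3) is carried by one of them.

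Consider kind (2), and put $Z=gM$. If $Z\cap\gamma Z\ne\emptyset$, then $\gamma$ centralizes $E$. By Lemma~\ref{lem:levi} and Proposition~\ref{prop:criterion}, $\mu(Z)=0$. There are countably many fields $E\subset B$. For each of them there are finitely many cosets $gM$, because such a coset is determined by $M$ and by an isomorphism of $E\otimes k$ with the center of $\mathfrak m$.

Consider kind (3). There are countably many possibilities for $F'$ and $B'$. For each of them there are finitely many $k'$, since $k$ is a finite simple extension of the closure of $F'$. Fix a subfield form, and let $m$ be a probability measure in the natural class on $Z_0=Z(B',k')$. By the Lebesgue decomposition there is an $m$-conull Borel set $Z\subset Z_0$ on which $\mu$ is absolutely continuous with respect to $m$. Every $\nu$ attached to this form is carried by $\Gamma Z$, so it remains to prove that $\mu(Z)=0$.

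Let $\gamma\in\GG(F)$ satisfy $\mu(Z\cap\gamma Z)>0$. Then $m(Z_0\cap\gamma Z_0)>0$. Put $x=g_1^{-1}\gamma^{-1}g_1$. We find that $xs\in\SL_d(k')A$ for a set of $s\in\SL_d(k')$ of positive Haar measure. Looking at first columns, $x$ maps a subset of $\mathbb P^{d-1}(k')$ of positive measure into $\mathbb P^{d-1}(k')$. Such a subset contains $d+1$ points in general position. A projective transformation is determined by their images, so $x\in k^\times\GL_d(k')$. The identity \eqref{eq:rational} holds for every subfield form, and it gives $\gamma\in F^\times B'$. Now Lemma~\ref{lem:subfield} and Proposition~\ref{prop:criterion} show that $\mu(Z)=0$.
\end{proof}

\section{No escape of mass}\label{sec:escape}

Let $B=\Mat_d(F)$, and let $\phi$ be as in Theorem~\ref{thm:escape}. We use two facts about it. By Harder \cite{Har}, $\phi$ has compact support. By L.~Lafforgue \cite{Laf}, its Satake parameters at each $v\notin S$ all have the same absolute value. As in \cite{Sou}, we work at a height where the desired bound fails most badly and apply many Hecke operators there. The use of an exponential weight is in the spirit of \cite{FH}.

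\subsection{Heights}
Shrinking $\Kf$, we may assume that it lies in $\prod_{v\ne\infty}\SL_d(\cO_v)$. An element $g\in\SL_d(\Ad)$ defines a vector bundle of degree $0$, with generic fiber $F^d$ and local lattices $g_v\cO_v^d$. For a subspace $L\subset F^d$ let $\deg(L,g)$ be the degree of the corresponding subbundle. If $0<r=\dim L<d$, put
\begin{equation}\label{eq:height}
y(L,g)=\frac{\deg(L,g)}{r(d-r)},\qquad h(g)=\max_Ly(L,g).
\end{equation}
Both take values in $(d!)^{-2}\Z$. By reduction theory the sets $\{h\le t\}\subset X$ are compact.

Put $\epsilon=d^{-2}$. If $t>0$ and $h(g)\le(1+\epsilon)t$, then at most one subspace $L$ of each dimension $r$ has $y(L,g)\ge(1-\epsilon)t$. Indeed, for two such subspaces the inequality $\deg L+\deg L'\le\deg(L\cap L')+\deg(L+L')$ would give $(1-\epsilon)r(d-r)\le(1+\epsilon)(r(d-r)-1)$, which is false.

Fix $r$, let $P$ be the stabilizer of $F^r\subset F^d$, and let $N$ be its unipotent radical. The covering
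\[
X_r=P(F)\backslash\SL_d(\Ad)/\Kf\longrightarrow X
\]
parametrizes the pairs $(L,g)$ with $\dim L=r$. We regard $y$, $h$ and $\phi$ as functions on $X_r$.

For $v\notin S$ put $a_v=\diag(\varpi_v^{d-r}I_r,\varpi_v^{-r}I_{d-r})$. Let $\mathcal N_v$ be a set of representatives for $N(\cO_v)/a_vN(\cO_v)a_v^{-1}$. Every point of $X_r$ has a representative $g$ with $g_v\in P(F_v)$, and we set
\[
U_vf(g)=\abs{\mathcal N_v}^{-1/2}\sum_{n\in\mathcal N_v}f(gna_v).
\]
This is right translation by $a_v$, normalized to be unitary for the left Haar measure of $P(F_v)$, followed by averaging over $N(\cO_v)$. So $\norm{U_v}\le1$ on $L^2(X_r)$, and $U_v$ commutes with $U_w$ and $U_w^*$ for $w\ne v$. Also
\begin{equation}\label{eq:shift}
y(gna_v)=y(g)-\deg v,\qquad h(gna_v)=h(g)+O(\deg v).
\end{equation}

\begin{lem}\label{lem:relation}
Let $\ell=\binom dr$. There is a relation $\sum_{s=0}^\ell c_{v,s}U_v^s\phi=0$ with $\abs{c_{v,0}}=1$ and $\abs{c_{v,s}}\le2^\ell$.
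\end{lem}

\begin{proof}
Write $a_v=\lambda(\varpi_v)$, and let $\Theta_\lambda$ be the corresponding Bernstein element of the Iwahori--Hecke algebra. For $g_v\in P(F_v)$ we have $\Theta_\lambda^s\phi(g)=U_v^s\phi(g)$. The element $\Theta_\lambda$ is a root of $\prod_{\lambda'}(T-\Theta_{\lambda'})$, where $\lambda'$ runs over the $\ell$ permutations of $\lambda$. The coefficients of this polynomial are central, and they act on spherical vectors through the Satake isomorphism \cite{HKP}. On $\phi$ the polynomial thus becomes $\prod_{\lambda'}(T-z^{\lambda'})$, whose roots have absolute value one.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:escape}}
Fix $\alpha>0$ with $e^{2^d\alpha}\le q_0^{1/2}$. For $t\ge\alpha^{-2}$ put
\[
\omega(t)=\alpha t-\sqrt t,\qquad \mathsf m(t)=\mu_\phi(\{h=t\}).
\]
We may assume that $\mathsf m$ is not identically zero. As $\phi$ has compact support, $\mathsf m(t)e^{\omega(t)}$ attains its maximum at some $t_0$. We show that $t_0\ll1$. This gives $\mathsf m(t)\ll e^{-\omega(t)}$, and the theorem follows by summing over $t$.

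Suppose that $t_0$ is large. Choose $r$ such that, on a part of $\{h=t_0\}$ of mass at least $\mathsf m(t_0)/d$, the maximum in \eqref{eq:height} is attained in dimension $r$. The set
\[
\Omega=\{y\ge(1-\epsilon)t_0,\ h\le(1+\epsilon)t_0\}\subset X_r
\]
injects into $X$. Define $\Omega'\subset\Omega$ in the same way with $\epsilon/2$ in place of $\epsilon$. Put $\beta=\omega'(t_0)\in[\alpha/2,\alpha]$ and
\[
f=\mathsf m(t_0)^{-1/2}\,1_\Omega\,e^{\beta(y-t_0)/2}\phi .
\]
By the choice of $t_0$, the integral of $\abs f^2$ over $\{y=t',\,h=t\}$, where $t'\le t$, is at most
\[
e^{\beta(t'-t_0)+\omega(t_0)-\omega(t)}=\exp\Big(-\beta(t-t')-\frac{(\sqrt t-\sqrt{t_0})^2}{2\sqrt{t_0}}\Big).
\]
There are $O(t_0^2)$ relevant pairs $(t',t)$. So, for some $c>0$,
\begin{equation}\label{eq:fnorm}
1\ll\norm f\ll t_0,\qquad\norm{f1_{\Omega\setminus\Omega'}}\ll e^{-c\sqrt{t_0}} .
\end{equation}

Choose $m$ with $q_0^m\asymp t_0^{4\ell+6}$, and let $\cP$ be the set of places of degree $m$. For $v\in\cP$ and real $\theta$ define
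\[
D_v(\theta)=\sum_{s=0}^\ell c_{v,s}\,e^{(\beta/2-i\theta)ms}U_v^s,\qquad D_v=D_v(0).
\]
By the choice of $\alpha$, $\norm{D_v(\theta)}\ll q_0^{m/4}$. By Lemma~\ref{lem:relation} and \eqref{eq:shift}, $D_vf(g)=0$ if all the points entering this sum lie in $\Omega$. Otherwise none of them lies in $\Omega'$, because $m\ll\log t_0$. Hence
\begin{equation}\label{eq:almost}
\norm{D_vf}\ll q_0^{m/4}e^{-c\sqrt{t_0}}.
\end{equation}

For $0\le\theta\le1/t_0$ put $f_v=D_v(\theta)f$ and $\sigma(\theta)=\sum_{v\in\cP}\norm{f_v}^2$. We bound $\sigma(\theta)$ from above. By \eqref{eq:shift}, $D_v(e^{i\theta(y-t_0)}f)=e^{i\theta(y-t_0)}f_v$. On the support of $f_v$ we have $\abs{\theta(y-t_0)}\le1$. Therefore
\[
\tfrac12\sigma(\theta)\le\operatorname{Re}\Big\langle e^{i\theta(y-t_0)}f,\sum_vD_v^*f_v\Big\rangle\le\norm f\,\Big\|\sum_vD_v^*f_v\Big\| .
\]
For $v\ne w$ we have
\[
\langle D_v^*f_v,D_w^*f_w\rangle=\langle D_v^*D_v(\theta)D_wf,f_w\rangle .
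\]
Since $q_0^m$ is polynomial in $t_0$, \eqref{eq:almost} shows that these terms contribute $O(1)$ in total. Thus $\sigma(\theta)^2\ll t_0^2\,(q_0^{m/2}\sigma(\theta)+1)$, and so
\begin{equation}\label{eq:upper}
\sigma(\theta)\ll t_0^2\,q_0^{m/2}.
\end{equation}

For the lower bound, view $D_v(\theta)f$ as a polynomial of degree at most $\ell$ in $e^{-i\theta m}$. Its constant term has norm $\norm f$. Interpolate at the points $\theta_s=s/(\ell t_0)$, $0\le s\le\ell$. The corresponding values of $e^{-i\theta m}$ are $\gg1/t_0$ apart, so $\norm f\ll t_0^\ell\max_s\norm{D_v(\theta_s)f}$. Squaring and summing over $v$, we find an $s$ with
\[
\sigma(\theta_s)\gg\abs\cP\,t_0^{-2\ell}\gg q_0^m\,t_0^{-2\ell}/m .
\]
With \eqref{eq:upper} this gives $t_0^{2\ell+3}\asymp q_0^{m/2}\ll t_0^{2\ell+2}\log t_0$. Hence $t_0\ll1$, as required. \qed

\section{Proof of Theorem \ref{thm:que}}\label{sec:lift}

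It remains to prove that the limit measures are $A$-invariant. For $d=2$ this property of the lift is due to Nelson \cite{Nel}.

Fix $R\ge1$, and suppose that $c(\chi)\ge8R+4$. Consider integer vectors $\rr=(r_{ij})_{i>j}$ with $\abs{r_{ij}-c_{ij}/2}\le R$. Let $N(\rr)$ be the set of lower unipotent matrices with $\ord n_{ij}\ge r_{ij}$. With $c_{ii}=0$, the conductors satisfy $c_{ij}\le\max(c_{il},c_{lj})$, so $N(\rr)$ is a group. Let $f_\rr\in I(\chi)$ be supported on $P_0N(\rr)$ and equal to $1$ on $N(\rr)$.

\begin{lem}\label{lem:lift}
Let $Q$ be a $K_m$-invariant Hermitian form on $I(\chi)$. If $c(\chi)$ is large in terms of $m$ and $R$, then $q^{\sum r_{ij}}Q(f_\rr,f_\rr)$ does not depend on $\rr$.
\end{lem}

\begin{proof}
It suffices to compare $\rr$ with the vector $\rr'$ obtained by adding $1$ to one entry $r_{ij}$. For $x\in\varpi^{r_{ij}}\cO/\varpi^{r_{ij}+1}\cO$ put $f^x=u_{ij}(-x)f_{\rr'}$. This is the part of $f_\rr$ on which $n_{ij}\equiv x$, so $f_\rr=\sum_xf^x$. Since $u_{ij}(x)\in K_m$, we only need to show that the $q$ vectors $f^x$ are $Q$-orthogonal.

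Let $\ord y\ge c_{ij}-1-r_{ij}$, so that $u_{ji}(y)\in K_m$. We claim that
\begin{equation}\label{eq:eigen}
u_{ji}(y)f^x=(\chi_i/\chi_j)(1+xy)\,f^x .
\end{equation}
Distinct $x$ give distinct characters of $y$, so orthogonality will follow.

Let $n\in N(\rr)$. The matrix $nu_{ji}(y)n^{-1}$ has entries $\delta_{st}+w_{st}$, where $w_{st}=y\,n_{sj}(n^{-1})_{it}$. Here $w_{st}=0$ unless $s\ge j$ and $t\le i$, and
\begin{equation}\label{eq:val}
\ord w_{st}\ge\tfrac12(c_{sj}+c_{ji}+c_{it})-3R-1 .
\end{equation}
Since $(w_{st})$ has rank one, Gaussian elimination gives $nu_{ji}(y)n^{-1}=bn'$ explicitly, with $b\in P_0$ and $n'$ lower unipotent. In terms of the units $\Delta_s=1+\sum_{t\ge s}w_{tt}$,
\[
b_{ss}=1+w_{ss}/\Delta_{s+1},\qquad n'_{st}=w_{st}/\Delta_s\quad(s>t).
\]

If $s>t$, at least two of the three conductors in \eqref{eq:val} are non-zero, and the largest is at least $c_{st}$. Their sum is then at least $c_{st}+c(\chi)$, which gives $\ord n'_{st}\ge r_{st}+1$. So $n'n\in N(\rr)$ and $f^x(n'n)=f^x(n)$. In particular $u_{ji}(\pm y)$ preserves $P_0N(\rr)$.

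If $j<s<i$, the two largest of $c_{sj},c_{ji},c_{is}$ are equal, so \eqref{eq:val} gives $\ord w_{ss}\ge c_{sj}$. As $\det b=1$, we obtain
\[
\chi(b)=\prod_s(\chi_s/\chi_j)(b_{ss})=(\chi_i/\chi_j)(1+yn_{ij}).
\]
Since $nu_{ji}(y)=bn'n$, this proves \eqref{eq:eigen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:que}]
Let $\iota_j\colon I(\chi^{(j)})\to L^2(X)$ send $f$ to the restriction of $f\otimes\xi_j$. This map is $G$-equivariant, and its image consists of Hecke eigenfunctions. Fix $a\in A$ and a compactly supported $K_m$-invariant function $\psi$ on $X$.

The vector $f_\chi$ is $f_\rr$ for $r_{st}=\lceil c_{st}/2\rceil$. Its translate by $a$ is a multiple of $f_{\rr'}$, where $r'_{st}=r_{st}+\ord(a_s/a_t)$. Apply Lemma~\ref{lem:lift} to the two forms
\[
\int_X\psi\,\iota_jf\,\overline{\iota_jf'}\,dx\qquad\text{and}\qquad\int_X\iota_jf\,\overline{\iota_jf'}\,dx ,
\]
and take the ratio. For all large $j$ we get
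\[
\int_X\psi(x)\abs{\phi_j(xa)}^2dx=\int_X\psi(x)\abs{\phi_j(x)}^2dx .
\]
So every subsequential limit of $\mu_{\phi_j}$ is $A$-invariant. By Theorem~\ref{thm:main} it is a multiple of $dx$. It has mass one, by compactness of $X$ if $B$ is a division algebra, and by Theorem~\ref{thm:escape} if $B$ is split.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW} U.~Baumgartner and G.~Willis, \emph{Contraction groups and scales of automorphisms of totally disconnected locally compact groups}, Israel J. Math. 142 (2004).

\bibitem{BL} J.~Bourgain and E.~Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).

\bibitem{EKL} M.~Einsiedler, A.~Katok and E.~Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006).

\bibitem{ELM} M.~Einsiedler, E.~Lindenstrauss and A.~Mohammadi, \emph{Diagonal actions in positive characteristic}, Duke Math. J. 169 (2020); arXiv:1705.10418.

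\bibitem{FH} R.~Froese and I.~Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982).

\bibitem{Fur} H.~Furstenberg, \emph{A note on Borel's density theorem}, Proc. Amer. Math. Soc. 55 (1976).

\bibitem{HKP} T.~Haines, R.~Kottwitz and A.~Prasad, \emph{Iwahori--Hecke algebras}, J. Ramanujan Math. Soc. 25 (2010).

\bibitem{Har} G.~Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).

\bibitem{How} R.~Howe, \emph{On the principal series of $\GL_n$ over $p$-adic fields}, Trans. Amer. Math. Soc. 177 (1973).

\bibitem{KK} I.~Kaneko and S.~Koyama, \emph{Quantum unique ergodicity for Eisenstein series on Bruhat--Tits buildings}, arXiv:2303.09327.

\bibitem{Laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem{Lin} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

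\bibitem{LSV} A.~Lubotzky, B.~Samuels and U.~Vishne, \emph{Ramanujan complexes of type $\tilde A_d$}, Israel J. Math. 149 (2005).

\bibitem{Mac} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem{Mar} S.~Marshall, \emph{Upper bounds for Maass forms on semisimple groups}, arXiv:1405.7033.

\bibitem{Nel} P.~D.~Nelson, \emph{Microlocal lifts and quantum unique ergodicity on $\GL_2(\mathbb Q_p)$}, Algebra Number Theory 12 (2018); arXiv:1601.02528.

\bibitem{Pra} G.~Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann. of Math. 105 (1977).

\bibitem{Roc} A.~Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

\bibitem{RS} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

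\bibitem{ST} Z.~Shem-Tov, \emph{Positive entropy using Hecke operators at a single place}, arXiv:2002.08057.

\bibitem{SS1} Z.~Shem-Tov and L.~Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.

\bibitem{SS2} Z.~Shem-Tov and L.~Silberman, \emph{Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds}, arXiv:2402.18218.

\bibitem{SV1} L.~Silberman and A.~Venkatesh, \emph{On quantum unique ergodicity for locally symmetric spaces}, Geom. Funct. Anal. 17 (2007).

\bibitem{SV2} L.~Silberman and A.~Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, arXiv:1606.02267.

\bibitem{Sou} K.~Soundararajan, \emph{Quantum unique ergodicity for $\SL_2(\Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010).

\end{thebibliography}

\end{document}
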